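\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Invariant measures of the stochastic quantization equation on the plane are Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
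\maketitle

\noindent{\bf Abstract}

We prove that the invariant measures of the dynamical $P(\Phi)_2$ model on $\R^2$ are exactly the tempered Gibbs measures, with no assumption of small coupling or of translation invariance. The main tool is a local strong Feller estimate which is uniform in the volume. As a consequence, from every initial point the law of the solution approaches the set of Gibbs measures outside a set of times of density zero.

\vspace{2mm}
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 81S20, 82C31}

\vspace{1mm}
\noindent{\footnotesize{\bf Keywords}: stochastic quantization, Gibbs measure, strong Feller property, relative entropy, space-time white noise}

\section{Introduction}

We study the stochastic quantization equation of the $P(\Phi)_2$ model on the whole plane,
\begin{equation}\label{sqe}
\partial_t\phi=\Delta\phi-\phi-\wick{P'(\phi)}+\sqrt2\,\xi,\qquad \phi(0)=u.
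\end{equation}
Here $\xi$ is space-time white noise on $\R\times\R^2$, the colons denote Wick ordering, and $P$ is a real polynomial of even degree at least $4$ with positive leading coefficient. Parisi and Wu \cite{PW81} proposed to obtain Euclidean fields as the equilibrium states of such equations. In infinite volume the Euclidean fields are described by the Gibbs measures of Guerra, Rosen and Simon \cite{GRS75}, and at low temperature there can be more than one of them \cite{GJS75}.

On the torus this programme is complete. Strong solutions were constructed in \cite{DD03}, and the $P(\Phi)_2$ measure is the only invariant measure \cite{RZZ17b}, \cite{TW18}. The strong Feller property was proved in \cite{TW18}, and for a large class of singular equations in \cite{HM18}.

On the plane, Albeverio and R\"ockner \cite{AR91} built reversible weak solutions from a given Gibbs measure. The relation between Gibbs measures, integration by parts and reversibility was studied in \cite{AKR97}. Mourrat and Weber \cite{MW17} proved global well-posedness, and the two notions of solution were identified in \cite{RZZ17a}. These works lead from a Gibbs measure to an invariant measure. In the other direction, Bauerschmidt, Dagallier and Weber \cite{BDW25} showed that the $\Phi^4_2$ dynamics has a unique invariant measure when the susceptibility is finite. For $\Phi^4_3$ at small coupling see \cite{DHYZ25}, and for integration by parts and DLR equations on the line see \cite{BDV26}.

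For lattice systems the converse is classical. Holley and Stroock \cite{HS77} proved that in dimensions one and two every stationary measure of a stochastic Ising model is a Gibbs measure, at every temperature. This was extended to lattice diffusions in \cite{HS81}, \cite{Fri82}, \cite{BRW04}. The estimates in these proofs depend on the lattice spacing, and an invariant measure of \eqref{sqe} is not known a priori to be a limit of lattice invariant measures. To our knowledge it has remained open whether \eqref{sqe} can have invariant measures which are not Gibbs measures.

We show that it cannot. For every $P$, a probability measure is invariant if and only if it is a tempered Gibbs measure, and it is then reversible (Theorem \ref{main}). From every initial point the Dyson--Schwinger equations hold asymptotically, with a mean square error of order $1/\log T$ up to time $T$ (Theorem \ref{rate}). It follows that the law of the solution approaches the Gibbs measures outside a set of times of density zero, and that there are no non-constant time-periodic laws (Theorem \ref{attract}). We do not claim convergence along all times.

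One step of our proof resembles the argument of Zhu and Zhu \cite{ZZ17} for the Navier--Stokes equation. They combine a regularity property of the transition probabilities with an invariant measure of full support, in order to reach every initial point. The usual strong Feller property cannot play this role on the plane, since together with full support it forces the invariant measure to be unique. We work with a local bound on the gradient of the semigroup, which is independent of the volume and of the regularity of the function to which the semigroup is applied (Theorem \ref{sf}). We prove it on tori, for initial laws which have a density with respect to the invariant measure, by a weighted computation of Bakry--\'Emery type \cite{BE85}. Full support then carries it to every initial point on the plane. The bound says that the logarithmic gradient of the law, relative to the formal Gibbs weight, lies in $H^1_{\rm loc}$, although $\wick{P'(\phi)}$ is not a function. It therefore has traces on circles, and this lets us run the free energy argument of Holley and Stroock directly in the continuum.

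Section 2 defines Gibbs measures and states the solution theory that we need. Section 3 contains the local strong Feller estimate, and Section 4 the results on invariant measures. The Appendix proves the facts about solutions in the form in which we use them.

\section{Gibbs measures and stochastic quantization}

\subsection{Preliminary on Wick powers and Gibbs measures}

Put $A=1-\Delta$, $n=\deg P-1$ and $\jb{x}=(1+|x|^2)^{1/2}$. Let $B_r$ be the open disc of radius $r$ about the origin and $(f,g)$ the pairing on $\R^2$. We write $\|f\|_{H^s}=\|A^{s/2}f\|_{L^2}$ and $\C^\alpha=B^\alpha_{\infty,\infty}(\R^2)$. Unless we say otherwise, constants depend only on $P$ and on the exponents and cutoff functions involved.

Fix $\eta\in C_c^\infty(B_1)$ whose translates $\eta_z=\eta(\cdot-z)$, $z\in\Z^2$, satisfy $\sum_z\eta_z^2=1$, and set
$$
\|f\|_{s,z}=\|\eta_zf\|_{H^s},\qquad |f|_{\alpha,z}=\|\eta_zf\|_{\C^\alpha},\qquad \|f\|_{\C^\alpha_\sigma}=\sup_z\jb z^{-\sigma}|f|_{\alpha,z}.
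$$
Then $\sum_z\|f\|_{s,z}^2\asymp\|f\|_{H^s}^2$. We define $(f,g)=\sum_z(\eta_zf,\eta_zg)$ whenever the series converges absolutely. The state space $U$ is the closure of $C_c^\infty$ in $\C^{-\kappa}_\kappa$, where $0<\kappa\le10^{-3}n^{-3}$ is fixed. It is a separable Banach space, and $\C^{-\delta}_\delta$ is compactly embedded in it for $0<\delta<\kappa$.

Let $\theta\in C_c^\infty(B_1)$ be real, radial and equal to $1$ near $0$. For $N\in\{1,2,4,\dots\}$ let $\Theta_N$ be the Fourier multiplier $\theta(\cdot/N)$. It is an average of translations against a rapidly decreasing kernel, so for every $b$ and uniformly in $N$,
\begin{equation}\label{ql}
\|\Theta_Nf\|_{s,z}\lesssim\sum_y\jb{y-z}^{-b}\|f\|_{s,y}.
\end{equation}
The same holds for $|\cdot|_{\alpha,z}$. Let $c_N$ be the variance of $\Theta_N\phi(0)$ under the centred Gaussian measure on the plane with covariance $A^{-1}$. Put $\phi_N^{:k:}=H_k(\Theta_N\phi;c_N)$, where $H_k(\cdot\,;c)$ is the Hermite polynomial with variance $c$, and put $\phi_{1/2}^{:k:}=0$.

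\begin{definition}
A tempered distribution $\phi$ is \emph{regular} if $\phi_N^{:k:}$ converges in $|\cdot|_{-\delta,z}$ for all $k$, $z$ and $\delta>0$. The limit is denoted by $\phi^{:k:}$. A probability measure $\nu$ on $U$ is \emph{tempered} if $\nu$-almost every $\phi$ is regular and $\sup_z\int|\phi^{:k:}|^p_{-\delta,z}\,d\nu<\infty$ for all $k,p\ge1$ and $\delta>0$. A family of probability measures on $U$ is \emph{uniformly regular} if for all $k,p\ge1$ and $\delta>0$ there are $C,\varepsilon>0$ such that
\begin{equation}\label{ur}
\int|\phi_N^{:k:}-\phi_{N/2}^{:k:}|_{-\delta,z}^p\,d\nu\le CN^{-\varepsilon}
\end{equation}
for all $N$, $z$ and all $\nu$ in the family.
\end{definition}

For a polynomial $Q$ we define $\wick{Q(\phi)}$ and $\wick{Q(\phi)}_N$ by linearity. If $\phi$ is regular and $v\in\C^{1/2}_\sigma$ for some $\sigma$, then $\phi+v$ is regular and
\begin{equation}\label{binom}
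(\phi+v)^{:k:}=\sum_{i=0}^k\binom ki\phi^{:i:}v^{k-i}.
\end{equation}
Let $\F_r$ be the $\sigma$-algebra generated by $(\phi,f)$, $f\in C_c^\infty(B_r)$. For such $f$, the variable $(\phi^{:k:},f)$ agrees on regular distributions with an $\F_r$-measurable function. Indeed, if $\chi\in C_c^\infty(B_r)$ equals $1$ near the support of $f$, then on this support $\Theta_N(\phi-\chi\phi)$ decays faster than any power of $N$, while $\Theta_N\phi$ grows at most polynomially.

We use three standard facts about discs. Multiplication by $1_{B_r}$ is bounded on $H^{1/4}$, uniformly in $r\ge1$. The trace map $H^1\to L^2(\partial B_r)$ is bounded, uniformly in $r\ge1$. For $f\in H^{1/4}$, the function $1_{B_r}f$ is an $H^{1/4}$-limit of elements of $C_c^\infty(B_r)$. Since Wick powers lie in $H^{-1/4}_{\rm loc}$, for regular $\phi$ and $f\in C_c^\infty$ we can define
$$
V_r(\phi)=(\wick{P(\phi)},1_{B_r}),\qquad S_f(\phi)=(\phi,Af)+(\wick{P'(\phi)},f).
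$$
Let $\mu_r^D$ be the centred Gaussian measure whose covariance is the inverse of $A$ in $B_r$ with Dirichlet boundary conditions.

\begin{definition}
A tempered measure $\nu$ is a \emph{Gibbs measure} if for every $r\ge1$ there is a measurable decomposition $\phi=h+\psi$ such that, $\nu$-almost surely, $Ah=0$ in $B_r$ and the conditional law of $\psi$ given $h$ is proportional to
$$e^{-V_r(h+\psi)}\mu^D_r(d\psi).$$
We denote the set of tempered Gibbs measures by $\G$.
\end{definition}

These are the DLR equations, $h$ being the harmonic extension of the field outside $B_r$. A \emph{cylinder function} has the form $F=a((\phi,f_1),\dots,(\phi,f_m))$ with $a\in C_b^\infty$ and $f_i\in C_c^\infty$. We write $DF=\sum_i\partial_ia\,f_i$ and $D_fF=(DF,f)$. The error in the Dyson--Schwinger equations is
$$
\J(\nu;F,f)=\int(D_fF-FS_f)\,d\nu .
$$
The second part of the next lemma is a known type of characterisation, see \cite{AKR97}. We include a proof for the class of measures used here. Let $\gamma_m$ be the standard Gaussian measure on $\R^m$, $m\le\infty$.

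\begin{lemma}\label{ibp}
(i) The weak closure of a uniformly regular family is compact and uniformly regular, and its elements are tempered. For every cylinder function $F$ and $f\in C_c^\infty$, the function $\J(\cdot\,;F,f)$ is continuous on it.

(ii) A tempered measure $\nu$ belongs to $\G$ if and only if $\J(\nu;F,f)=0$ for all cylinder functions $F$ and all $f\in C_c^\infty$.
\end{lemma}

\begin{proof}
(i) The integrand in \eqref{ur} is continuous on $U$, so \eqref{ur} passes to weak limits. Summing over $N$ gives temperedness with uniform constants. In particular the moments of $\|\phi\|_{\C^{-\delta}_\delta}$ are bounded, which gives tightness. If $\wick{P'}$ is replaced by $\wick{P'}_N$, then $\J$ becomes continuous by uniform integrability. By \eqref{ur} these approximations converge uniformly.

(ii) Let $(e_i)\subset C_c^\infty(B_r)$ be an orthonormal basis of $H_0^1(B_r)$. Put $X_i=(\phi,Ae_i)$, $X_{\le m}=(X_1,\dots,X_m)$ and $h_m=\phi-\sum_{i\le m}X_ie_i$. A shift of $\phi$ along $e_i$, $i\le m$, does not change $h_m$. By \eqref{binom}, $V_r$ is a polynomial in $X_{\le m}$ for fixed $h_m$, and $S_{e_i}=X_i+\partial_{X_i}V_r$. Testing with products of a function of $X_{\le m}$ and a cylinder function of $h_m$, we see that $\J(\nu;\cdot\,,e_i)=0$ for all $i\le m$ if and only if
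\begin{equation}\label{fdlr}
\Law(X_{\le m}\mid h_m)\ \propto\ e^{-V_r}\gamma_m\quad\text{almost surely}.
\end{equation}
A Gibbs measure satisfies \eqref{fdlr}. As $r$ and $e_1$ are arbitrary, this proves one implication.

Suppose now that \eqref{fdlr} holds for all $m$. By the Gaussian logarithmic Sobolev inequality, the entropy of $\Law(X_{\le m},h_m)$ relative to $\gamma_m\otimes\Law(h_m)$ is at most
$$
\frac12\int\sum_{i\ge1}(\wick{P'(\phi)},e_i)^2\,d\nu<\infty .
$$
Hence $\Law(X)\ll\gamma_\infty$, so $\psi=\sum_iX_ie_i$ converges almost surely in $H^{-1}$. Then $h=\phi-\psi=\lim h_m$ satisfies $Ah=0$ in $B_r$. The entropy bound holds also for the pairs $(X_{\le m},h_{m'})$ with $m'\ge m$. Letting $m'\to\infty$ and then $m\to\infty$, lower semicontinuity shows that $\Law(X,h)$ has a density $g$ with respect to $\gamma_\infty\otimes\Law(h)$. Define $ge^{V_r}$ to be zero where $h+\psi$ is not regular. By \eqref{fdlr} this function does not depend on $X_{\le m}$, for any $m$. By Kolmogorov's zero-one law it is a function of $h$ alone. Since $\sum_iX_ie_i$ has law $\mu_r^D$ under $\gamma_\infty$, we get $\nu\in\G$.
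\end{proof}

\subsection{Stochastic quantization equation on $\T^2_L$ and $\R^2$}

Write $\xi=\partial_tW$ with a two-sided cylindrical Wiener process $W$. For $1\le L<\infty$ let $\T_L^2=\R^2/L\Z^2$, let $U_L$ be the set of $L$-periodic elements of $U$, and let $W^L$ be the periodic extension of the restriction of $W$ to $[-L/2,L/2)^2$. Put $U_\infty=U$ and $W^\infty=W$. Let $Z^L$ be the stationary solution of $dZ=-AZ\,dt+\sqrt2\,dW^L$.

We use the standard Wiener chaos estimates (see \cite{DD03}, \cite[Section 5]{MW17}, \cite[Section 2]{TW18}). For all $k,p\ge1$ and $\delta>0$ there is $\varepsilon>0$ such that
\begin{equation}\label{chaos}
\begin{aligned}
&\sup_{1\le L\le\infty}\ \sup_z\ \E\sup_{t\in[0,1]}|(Z^L_t)_N^{:k:}-(Z_t^L)_{N/2}^{:k:}|^p_{-\delta,z}\lesssim N^{-\varepsilon},\\
&\lim_{L\to\infty}\E\sup_{t\in[0,1]}|(Z_t^L)^{:k:}-(Z_t^\infty)^{:k:}|^p_{-\delta,z}=0\quad\text{for every }z.
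\end{aligned}
\end{equation}
We use the constant $c_N$ for all $L$. It differs from the variance on $\T^2_L$ by a quantity which converges at a polynomial rate in $N$, uniformly in $L$, and which vanishes as $L\to\infty$.

Fix $\sigma=1/(4n)$. For $u\in U_L$ put $Y_t=Z^L_t+e^{-tA}(u-Z_0^L)$. Following \cite{DD03}, a \emph{solution} of \eqref{sqe} with noise $W^L$ is a process $\phi=Y+v$, where $v$ is bounded in $\C^{1/2}_\sigma$ on bounded time intervals and
\begin{equation}\label{mild}
v_t=-\int_0^te^{-(t-s)A}\,\wick{P'(Y_s+v_s)}\,ds .
\end{equation}
The integrand is given by \eqref{binom}. For $L<\infty$ we also consider the regularised equation
\begin{equation}\label{gal}
d\phi^N=-\big(A\phi^N+\Theta_N\wick{P'(\phi^N)}_N\big)dt+\sqrt2\,dW^L,\qquad\phi_0^N=u.
\end{equation}
It has the invariant probability measure $\mu_L^N\propto\exp(-\int_{\T_L^2}\wick{P(\phi)}_N\,dx)\Law(Z_0^L)$. By Nelson's estimate \cite[Chapter V]{Sim74}, its density converges in every $L^p(\Law(Z_0^L))$, $p<\infty$, to a strictly positive limit. The limit defines the $P(\Phi)_2$ measure $\mu_L$. Being equivalent to the free field, $\mu_L$ has every smooth $L$-periodic function in its support.

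\begin{proposition}\label{sol}
(i) For $1\le L\le\infty$ and $u\in U_L$ there is a unique solution $\phi^L(u)$. The solutions form a Markov process on $U_L$.

(ii) The laws of $\phi_t^L(u)$, for $t\ge1$, $1\le L\le\infty$ and $u\in U_L$, form a uniformly regular family.

(iii) Let $u_i\in U_{L_i}$ converge to $u$ in $U$, where either $L_i=L$ for all $i$, or $L_i\to L=\infty$. Then $\phi_t^{L_i}(u_i)\to\phi_t^L(u)$ in $U$ in probability, for every $t\ge1$.

(iv) If $L<\infty$, $u\in U_L$ and $t>0$, then $\phi_t^N\to\phi_t^L$ and $(\phi_t^N)_N^{:k:}\to(\phi_t^L)^{:k:}$ in $\C^{-1/4}$ in probability as $N\to\infty$, for every $k$.
\end{proposition}

This follows by the methods of \cite{MW17}, \cite{RZZ17a}, \cite{TW18}, and a proof is given in the Appendix. We denote the semigroup on the plane by $(\mathcal P_t)$, and write $\nu_t=\nu\mathcal P_t$ for a probability measure $\nu$ on $U$. Let $\mathcal K$ be the weak closure of the set of all mixtures of the laws in (ii). Lemma \ref{ibp}(i) applies to $\mathcal K$, and $\nu_t\in\mathcal K$ for all $\nu$ and $t\ge1$.

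\section{Local Strong Feller Property}

For a reversible diffusion with invariant measure $\mu$ and initial law $\rho\mu$, the law at time $t$ is $(\mathcal P_t\rho)\mu$. In that situation the field $j_t$ below is $D\log\mathcal P_t\rho$, and \eqref{jbound} is a local bound on $\int|D\mathcal P_t\rho|^2/\mathcal P_t\rho\,d\mu$ which does not involve $D\rho$.

\begin{theorem}\label{sf}
There is a constant $C$, depending only on $P$, with the following property. For every probability measure $\nu$ on $U$ there is a measurable map $j:[2,\infty)\times U\to H^1_{\rm loc}$ such that
\begin{equation}\label{jbound}
\sup_{z\in\Z^2}\ \sup_{T\ge2}\int_T^{T+1}\!\!\int\|j_t\|_{1,z}^2\,d\nu_t\,dt\le C,
\end{equation}
and, for almost every $t$, all cylinder functions $F$ and all $f\in C_c^\infty$,
\begin{equation}\label{jdef}
\J(\nu_t;F,f)=-\int F\,(j_t,f)\,d\nu_t .
\end{equation}
\end{theorem}

\begin{proof}
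Fix $z_0\in\Z^2$ and $L<\infty$. Let $\rho$ be a $C_b^\infty$ function of finitely many Fourier coefficients with $\inf\rho>0$. Start \eqref{gal} from the probability measure proportional to $\rho\mu_L^N$.

Let $K$ be the space of real $L$-periodic trigonometric polynomials with frequencies of modulus at most $N$. Give it the inner product of $L^2(\T_L^2)$, and let $(e_a)$ be an orthonormal basis and $\pi_N$ the orthogonal projection onto $K$. Then $\psi_t=\pi_N\phi_t^N$ is the diffusion on $K$ with generator
$$
\mathcal L=\sum_aD_{e_a}^2-DS\cdot D,\qquad S(\psi)=\int_{\T_L^2}\Big(\frac12\psi A\psi+\wick{P(\psi)}_N\Big)dx.
$$
In Steps 1--3, $D$ is the gradient on $K$ and $\nabla$ is the spatial gradient. We have
$$
DS=A\psi+\Theta_N\wick{P'(\psi)}_N,\qquad S''g=Ag+\Theta_N(Q\,\Theta_Ng),\qquad Q=\wick{P''(\psi)}_N.
$$
For large $N$, $\rho$ is a function on $K$, and the law of $\psi_t$ is proportional to $\rho_te^{-S}d\psi$ with $\rho_t=e^{t\mathcal L}\rho$. Put $j=D\log\rho_t$. This is an element of $K$, which we view as a periodic function on $\R^2$. The polynomial $S$ grows at least quadratically and $S''$ is bounded below. Hence all derivatives of $\rho_t$ grow at most polynomially, locally uniformly in $t$. Together with $\rho_t\ge\inf\rho$, this justifies the integrations by parts below. The symbol $\E$ refers to the law of $\psi_t$.

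Let $w(x)=\jb{x-z_0}^{-3}$ and define
$$
I(t)=\E\int_{\R^2}wj^2,\qquad \Gamma(t)=\E\sum_a\int_{\R^2}w\,(D_{e_a}j)^2,\qquad M(t)=\sum_zw(z)\,\E\,m_z,
$$
where $m_z=\|j\|_{1,z}^2+\|j\|_{-3,z}^4$. With $q_z=1+\sum_y\jb{y-z}^{-3}|Q|_{-1/4,y}$, we also put
$$
R(t)=\sum_zw(z)\,\E\big(q_z^{16}+\|DS\|_{-3,z}^4\big).
$$
The constants in Steps 1--3 are independent of $z_0$, $L$, $N$ and $\rho$.

\medskip
\emph{Step 1: the derivative of $I$.} We differentiate the equation $\partial_t\log\rho_t=\mathcal L\log\rho_t+|D\log\rho_t|^2$ and obtain
$$\partial_tj=\mathcal Lj+2D_jj-S''j.$$
For a smooth function $\Phi(t,\psi)$ we have $\frac d{dt}\E\Phi=\E(\partial_t\Phi+\mathcal L\Phi)$ and $\E(\mathcal L\Phi+D_j\Phi)=0$. Thus $\frac d{dt}\E\Phi=\E(\partial_t-\mathcal L-2D_j)\Phi$. The choice $\Phi=\int wj^2$ gives
$$
I'=-2\Gamma-2\E(wj,Aj)-2\E\big(\Theta_N(wj),Q\,\Theta_Nj\big).
$$
Since $|\Delta w|\lesssim w$,
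$$
2(wj,Aj)=2\int w(j^2+|\nabla j|^2)-\int j^2\Delta w\ge\sum_zw(z)\big(c\|j\|_{1,z}^2-C\|j\|_{0,z}^2\big).
$$
Multiplication is continuous from $\C^{-1/4}\times H^{1/2}$ to $H^{-1/2}$. Using \eqref{ql}, the bound $w(y)\lesssim w(z)\jb{y-z}^3$ and the Cauchy--Schwarz inequality, we find
$$
\begin{aligned}
\big|\big(\Theta_N(wj),Q\,\Theta_Nj\big)\big|&\lesssim\sum_zw(z)|Q|_{-1/4,z}\Big(\sum_y\jb{y-z}^{-6}\|j\|_{1/2,y}\Big)^2\\
&\lesssim\sum_yw(y)\,q_y\|j\|_{1/2,y}^2 .
\end{aligned}
$$
Interpolation between $H^1$ and $H^{-3}$ gives
\begin{equation}\label{interp}
\|j\|_{1/2,z}^2\le\|j\|_{1,z}^{7/4}\|j\|_{-3,z}^{1/4}\le m_z^{15/16},\qquad\|j\|_{0,z}^2\le\|j\|_{1,z}^{3/2}\|j\|_{-3,z}^{1/2}\le m_z^{7/8}.
\end{equation}
By Young's inequality, for every $\varepsilon>0$,
\begin{equation}\label{step1}
I'\le-2\Gamma-c\sum_zw(z)\E\|j\|_{1,z}^2+\varepsilon M+C_\varepsilon R.
\end{equation}

\emph{Step 2: $\Gamma$ controls the fourth moments.} Let $\Lambda:K\to H^{-3}$ be the map $g\mapsto\eta_zg$. Its Hilbert--Schmidt norm is bounded uniformly in $z$, $L$ and $N$. Indeed, $A^{-3/2}\eta_z$ has a square integrable kernel, and restriction from $L^2(\T^2_L)$ to $L^2(z+B_1)$ is bounded uniformly in $L\ge1$.

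For a vector field $X$ on $K$ we have $\E\dv X=\E\,X\cdot(DS-j)$. Take $X=\|\Lambda j\|^2\Lambda^*\Lambda j$. Then
$$
\E\|\Lambda j\|^4=\E\|\Lambda j\|^2\langle\Lambda j,\Lambda DS\rangle_{H^{-3}}-\E\dv X,
$$
and
$$
|\dv X|\le3\|\Lambda\|_{HS}\|\Lambda j\|^2\Big(\sum_a\|\Lambda D_{e_a}j\|^2\Big)^{1/2}.
$$
Young's inequality yields
$$\E\|j\|_{-3,z}^4\lesssim\E\sum_a\|D_{e_a}j\|_{0,z}^2+\E\|DS\|_{-3,z}^4.$$
We multiply by $w(z)$ and sum, which gives
\begin{equation}\label{step2}
\sum_zw(z)\E\|j\|_{-3,z}^4\lesssim\Gamma+R.
\end{equation}

\emph{Step 3: removing the initial value of $I$.} By \eqref{step1} and \eqref{step2} with $\varepsilon$ small, $I'\le-cM+CR$. By \eqref{interp} and H\"older's inequality, $I\lesssim M^{7/8}$. Therefore, for $1\le t\le3$,
$$
\frac d{dt}\big[(t-1)^8I\big]\le C\big[(t-1)^8M\big]^{7/8}-c(t-1)^8M+CR\le-\frac c2(t-1)^8M+C'(1+R).
$$
Integrating over $[1,3]$ and keeping only the term $z=z_0$ in $M$, we get
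\begin{equation}\label{step3}
\int_2^3\E\|j\|_{1,z_0}^2\,dt\lesssim1+\int_1^3R(t)\,dt.
\end{equation}

\emph{Step 4: the limit $N\to\infty$.} The law of $\phi_t^N$ is bounded by a multiple of $\mu_L^N$. By Nelson's estimate and \eqref{chaos}, all moments of $|(\phi_t^N)_N^{:k:}|_{-1/4,z}$ and of $\|\psi_t\|_{-1,z}$ are bounded uniformly in $N$, $t$ and $z$, by constants which depend on $L$ and $\rho$. The initial laws converge in total variation to the normalisation of $\rho\mu_L$. Let $\lambda_t$ be the law of $\phi^L_t$ with this initial law.

By Proposition \ref{sol}(iv) and uniform integrability, the moments just mentioned converge to those of $|\phi^{:k:}|_{-1/4,z}$ and $\|\phi\|_{-1,z}$ under $\lambda_t$. For $t\ge1$ these limits are bounded independently of $L$ and $\rho$, by Proposition \ref{sol}(ii). Dominated convergence gives $\limsup_N\int_1^3R\,dt\le C$, where $C$ depends only on $P$.

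Take finitely many cylinder functions $F_i$, functions $f_i\in C_c^\infty$ and continuous functions $\alpha_i$ on $[2,3]$. Put $g_i=\eta_{z_0}f_i$. Suppose that $L$ is so large that $\eta_{z_0}$ and the test functions occurring in the $F_i$ are supported in $(-L/2,L/2)^2$. If $\bar g_i$ is the periodisation of $g_i$, integration by parts in $K$ gives
$$
\E\big[D_{\pi_N\bar g_i}F_i-F_i\,(DS,g_i)\big]=-\E\big[F_i\,(\eta_{z_0}j,f_i)\big].
$$
The left side converges to $\J(\lambda_t;F_i,g_i)$, boundedly in $t$. Hence \eqref{step3} implies
\begin{equation}\label{dual}
\Big|\int_2^3\sum_i\alpha_i(t)\J(\lambda_t;F_i,\eta_{z_0}f_i)\,dt\Big|^2\le C\int_2^3\!\!\int\Big\|\sum_i\alpha_i(t)F_if_i\Big\|_{H^{-1}}^2d\lambda_t\,dt .
\end{equation}

\emph{Step 5: every initial point.} By Lemma \ref{ibp}(i), the inequality \eqref{dual} is preserved when $\lambda_t\in\mathcal K$ converges weakly for every $t$. Let $u$ be smooth and $L$-periodic. It lies in the support of $\mu_L$, and the normalised indicator of a small ball around $u$ can be approximated in $L^1(\mu_L)$ by functions $\rho$ as above. So $\delta_u$ is a weak limit of the initial laws of Step 4. By Proposition \ref{sol}(iii), \eqref{dual} holds for $\lambda_t=\Law(\phi_t^L(u))$.

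Every $u\in U$ is a limit in $U$ of smooth $L_i$-periodic functions with $L_i\to\infty$: approximate $u$ by test functions and periodise these with large periods. Thus \eqref{dual} holds for $\lambda_t=\delta_u\mathcal P_t$. Integrating in $u$ and using Jensen's inequality, we obtain it for $\lambda_t=\nu_t$.

By the Riesz representation theorem there is $j^{z_0}\in L^2(dt\,d\nu_t;H^1)$ on $[2,3]\times U$, of squared norm at most $C$, such that
$$\J(\nu_t;F,\eta_{z_0}f)=-\int F\,(j_t^{z_0},f)\,d\nu_t$$
for almost every $t$. By separability, the exceptional set of times can be chosen independent of $F$ and $f$. Since $f=\sum_z\eta_z^2f$, the field $j=\sum_z\eta_zj^z$ satisfies \eqref{jbound} and \eqref{jdef} on $[2,3]$. Applying this result to $\nu_1,\nu_2,\dots$ completes the proof.
\end{proof}

\section{Invariant measures on the plane}

For $r\ge1$ and $g\in H^1_{\rm loc}$, let $\mathcal H_rg$ be the function which vanishes in $B_r$ and which, outside $B_r$, is the $H^1$ solution of $Ah=0$ with boundary values $g$. Put
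$$
\mathcal N_r(\ell)^2=\sum_z\jb{|z|-r}^{-4}\|\ell\|^2_{-1/4,z}.
$$
The weights in this sum add up to at most $Cr$. This is where the dimension enters the free energy argument.

\begin{lemma}\label{harm}
Uniformly in $r\ge1$, we have $|(\mathcal H_rg,\ell)|\lesssim\|g\|_{L^2(\partial B_r)}\,\mathcal N_r(\ell)$.
\end{lemma}

\begin{proof}
Let $h=\mathcal H_rg$ and assume $\|g\|_{L^2(\partial B_r)}=1$. Since $\Delta(h^2)\ge2h^2$ outside $\overline B_r$, the mean $m(s)$ of $h^2$ over $\partial B_s$ satisfies $m''+m'/s\ge2m$ for $s>r$. It tends to zero at infinity. The function $e^{-s}$ satisfies the reverse inequality, so the maximum principle gives $m(s)\le m(r+)e^{r-s}$. Hence
$$
\int_{\partial B_{r+\tau}}h^2\le(1+\tau)e^{-\tau},\qquad\tau>0.
$$
Take a smooth dyadic partition of unity in $\tau=|x|-r$, and write $h=\sum_{i\in\Z}h_i$ with $h_i$ supported in $\{2^{i-1}\le\tau\le2^{i+1}\}$. The last bound and Caccioppoli's inequality give
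$$
\|h_i\|_{L^2}\lesssim2^{i/2}e^{-c2^i},\qquad\|h_i\|_{H^1}\lesssim2^{-i/2}e^{-c2^i}.
$$
By interpolation, $\|h_i\|_{H^{1/4}}\lesssim2^{i/4}e^{-c2^i}$. Moreover $\eta_zh_i=0$ unless $||z|-r|\le2^{i+1}+1$. Therefore
$$
\sum_z|(\eta_zh_i,\eta_z\ell)|\lesssim2^{i/4}e^{-c2^i}(1+2^i)^2\mathcal N_r(\ell),
$$
and the right side is summable over $i\in\Z$.
\end{proof}

The proof of the next theorem follows the scheme of \cite{HS77}. A similar time-averaged argument for deterministic gradient systems appears in \cite{GS01}.

\begin{theorem}\label{rate}
There is a constant $C$, depending only on $P$, with the following property. Let $\nu$ be any probability measure on $U$, let $a\ge1$ and let $T\ge\max(3,a^8)$. Then, for every $\F_a$-measurable cylinder function $F$ and every $f\in C_c^\infty(B_a)$,
$$
\frac1T\int_3^T|\J(\nu_t;F,f)|^2\,dt\le\frac{C}{\log T}\,\|F\|_\infty^2\|f\|_{L^2}^2 .
$$
\end{theorem}

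\begin{proof}
Let $j$ be given by Theorem \ref{sf}, and put $\ell=j-\wick{P'(\phi)}$. Let $\zeta(t)=\min(t-2,1)$, and let $\M$ denote integration over $[2,T]\times U$ against $T^{-1}\zeta(t)\,dt\,d\nu_t$. By \eqref{jbound} and Proposition \ref{sol}(ii),
\begin{equation}\label{lbound}
\sup_z\ \sup_{s\ge2}\int_s^{s+1}\!\!\int\|\ell_t\|_{-1/4,z}^2\,d\nu_t\,dt\lesssim1,\qquad\text{so that}\qquad\M\,\mathcal N_r(\ell)^2\lesssim r.
\end{equation}
For $r\ge1$ let $j^{(r)}_t$ be the conditional expectation of $j_t$ given $\F_r$ under $\nu_t$. It takes values in $H^1_{\rm loc}$. Define
$$
\mathcal D(r)=\M\int_{B_r}|j^{(r)}|^2,\qquad d(r)=\M\int_{\partial B_r}|j^{(r)}|^2 .
$$
By \eqref{jdef} it suffices to show that $\mathcal D(a)\lesssim1/\log T$. We shall use that, by It\^o's formula and \eqref{jdef}, every cylinder function $\Phi$ satisfies
\begin{equation}\label{fp}
\int\Phi\,d\nu_t-\int\Phi\,d\nu_s=-\int_s^t\!\!\int(j_\tau,D\Phi)\,d\nu_\tau\,d\tau,\qquad2\le s\le t.
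\end{equation}

\emph{Step 1: the interaction energy.} By truncation, using \eqref{jbound} and the moment bounds, \eqref{fp} extends to polynomials in $(\phi,g)$ with $g$ a Schwartz function. We apply it to $\wick{P(\phi)}_N(x)$ and integrate over $x\in B_r$. The integrand on the right becomes $(1_{B_r}\Theta_Nj,\wick{P'(\phi)}_N)$. The two factors converge in mean square, in $H^{1/4}$ and in $H^{-1/4}_{\rm loc}$ respectively. Thus $t\mapsto\int V_r\,d\nu_t$ is absolutely continuous, with derivative $-\int(1_{B_r}j_t,\wick{P'(\phi)})\,d\nu_t$. Since $|\int V_r\,d\nu_t|\lesssim r^2$, integration against $\zeta$ gives
\begin{equation}\label{energy}
\M\big(1_{B_r}j^{(r)},\wick{P'(\phi)}\big)=\M\big(1_{B_r}j,\wick{P'(\phi)}\big)\le Cr^2/T.
\end{equation}
The equality holds because $1_{B_r}\wick{P'(\phi)}$ is $\F_r$-measurable up to null sets, by Section 2.1.

\medskip
\emph{Step 2: the entropy relative to the free field.} Choose $f_i\in C_c^\infty(B_r)$, orthonormal in $H^{-1}$, whose span is dense in $C_c^\infty(B_r)$. The variables $X_i=(\phi,f_i)$ generate $\F_r$. The Schwartz functions $e_i=A^{-1}f_i$ are orthonormal in $H^1$, and their orthogonal complement consists of the functions which vanish in $B_r$. Hence the projections $\Pi_mg=\sum_{i\le m}(g,f_i)e_i$ converge strongly in $H^1$ to
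$$
\Pi g=1_{B_r}g+\mathcal H_rg .
$$
Both $\Pi_mg$ and $\Pi g$ depend only on the restriction of $g$ to $B_r$, so they are defined for $g\in H^1_{\rm loc}$. By Lemma \ref{harm} and the facts about discs in Section 2.1, the functional $(\cdot,\ell)$ on the range of $\Pi$ has an $H^1$-dual norm $\Lambda_r$ which satisfies
\begin{equation}\label{Lambda}
\sum_i(e_i,\ell)^2=\Lambda_r^2\lesssim\mathcal N_r(\ell)^2+\sum_{|z|\le r+1}\|\ell\|_{-1/4,z}^2 .
\end{equation}
By \eqref{lbound}, $\int_s^{s+1}\!\int\Lambda_r^2\,d\nu_t\,dt\lesssim r^2$ for all $s\ge2$.

Let $\E_t^m$ denote conditional expectation given $X_{\le m}$ under $\nu_t$. By truncation, \eqref{jdef} extends to $f=e_i$. As $D_{e_i}X_k=\delta_{ik}$ and $(\phi,Ae_i)=X_i$, it says that
$$
\int\big(\partial_ib(X_{\le m})-X_i\,b(X_{\le m})\big)d\nu_t=-\int b(X_{\le m})\,(e_i,\ell_t)\,d\nu_t
$$
for $b\in C_b^\infty(\R^m)$ and $i\le m$. So for almost every $t$ the law of $X_{\le m}$ has the form $\rho_t^m\gamma_m$, with $\rho_t^m\in W^{1,1}_{\rm loc}$ and $\partial_i\log\rho_t^m=\E_t^m(e_i,\ell_t)$. By \eqref{fp}, these laws solve the continuity equation with velocity $(-\E_t^m(j_t,f_i))_{i\le m}$.

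We now use the chain rule for the relative entropy \cite[Sections 8.3, 10.1 and 10.4]{AGS08}. It states the following. Suppose that a weakly continuous curve $\rho_t\gamma_m$ with finite second moments solves the continuity equation with velocity $v_t$, and that $v_t$ and $\nabla\log\rho_t$ lie in $L^2(dt\,\rho_t\,d\gamma_m)$. Then $\int\rho_t\log\rho_t\,d\gamma_m$ is absolutely continuous, with derivative $\int v_t\cdot\nabla\log\rho_t\ \rho_t\,d\gamma_m$.

The hypotheses hold by \eqref{jbound} and \eqref{Lambda}. So the entropy $\mathrm{Ent}_m(t)\ge0$ of the law of $X_{\le m}$ relative to $\gamma_m$ satisfies
$$
\mathrm{Ent}_m'(t)=-\int(\Pi_m\E_t^mj_t,\ell_t)\,d\nu_t .
$$
The Gaussian logarithmic Sobolev inequality gives $\mathrm{Ent}_m(t)\le\frac12\int\Lambda_r^2\,d\nu_t$ for almost every $t$. Therefore
$$
\M(\Pi_m\E^mj,\ell)=\frac1T\Big(\int_2^3\mathrm{Ent}_m(t)\,dt-\mathrm{Ent}_m(T)\Big)\le Cr^2/T .
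$$
By martingale convergence, $\Pi_m\E^mj\to\Pi j^{(r)}$ in $L^2(\M;H^1)$. Since $\Lambda_r\in L^2(\M)$, we can pass to the limit and obtain
\begin{equation}\label{entropy}
\M(\Pi j^{(r)},\ell)\le Cr^2/T .
\end{equation}

\emph{Step 3: the differential inequality.} We have
$$
(\Pi j^{(r)},\ell)=(1_{B_r}j^{(r)},j)-\big(1_{B_r}j^{(r)},\wick{P'(\phi)}\big)+(\mathcal H_rj^{(r)},\ell),
$$
and $\M(1_{B_r}j^{(r)},j)=\mathcal D(r)$. Add \eqref{energy} and \eqref{entropy}, and estimate the last term by Lemma \ref{harm} and \eqref{lbound}. This gives a constant $C_0$ such that
\begin{equation}\label{hs}
\mathcal D(r)\le C_0r^2/T+C_0\sqrt{r\,d(r)},\qquad r\ge1.
\end{equation}
If $r'>r$, then $\F_r\subset\F_{r'}$, and Jensen's inequality gives $\mathcal D(r')\ge\M\int_{B_{r'}}|j^{(r)}|^2$. Hence $\mathcal D$ is non-decreasing. The traces of an $H^1_{\rm loc}$ function depend continuously on the radius, so we also get $\mathcal D'(r)\ge d(r)$ at every point where $\mathcal D$ is differentiable.

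Put $R=T^{1/4}$, so that $R/a\ge T^{1/8}$. If $\mathcal D(a)\le2C_0T^{-1/2}$, there is nothing more to prove. Otherwise \eqref{hs} gives $\mathcal D(r)^2\le4C_0^2\,r\,\mathcal D'(r)$ for almost every $r\in[a,R]$. Since $-1/\mathcal D$ is non-decreasing,
$$
\frac1{\mathcal D(a)}\ge\int_a^R\frac{\mathcal D'(r)}{\mathcal D(r)^2}\,dr\ge\frac{\log(R/a)}{4C_0^2}\ge\frac{\log T}{32C_0^2}.\qedhere
$$
\end{proof}

\begin{theorem}\label{main}
For a probability measure $\nu$ on $U$ the following are equivalent.

(a) $\nu$ is invariant for $(\mathcal P_t)$.

(b) $\nu$ is a tempered Gibbs measure.

(c) $\nu$ is reversible for $(\mathcal P_t)$.
\end{theorem}

\begin{proof}
Assume (a). Then $\nu=\nu_1\in\mathcal K$, so $\nu$ is tempered. Given $F$ and $f$, choose $a$ large and let $T\to\infty$ in Theorem \ref{rate}. This gives $\J(\nu;F,f)=0$, and (b) follows from Lemma \ref{ibp}(ii).

The implication from (b) to (c) is due in substance to \cite{AR91} and \cite{RZZ17a}, and we recall the argument. Let $\mathbb H$ be the Hilbert space with squared norm $\sum_z\jb z^{-3}\|\cdot\|_{-3,z}^2$. The embedding $L^2\subset\mathbb H$ is Hilbert--Schmidt. By Lemma \ref{ibp}(ii) and temperedness, $\nu$ has the logarithmic gradient $-A\phi-\wick{P'(\phi)}$, which belongs to $L^2(\nu;\mathbb H)$. Under these conditions \cite{AR91} provides a stationary reversible process $X$ with marginal $\nu$, and a cylindrical Wiener process $W$ independent of $X_0$, such that
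$$dX=-(AX+\wick{P'(X)})\,dt+\sqrt2\,dW .$$
Extend $W$ independently to negative times, and define $Y$ with $u=X_0$. Then
$$v_t:=X_t-Y_t=-\int_0^te^{-(t-s)A}\,\wick{P'(X_s)}\,ds.$$
By stationarity and temperedness, $\wick{P'(X)}\in L^p([0,T];\C^{-1/4}_\sigma)$ almost surely for all finite $p$ and $T$. So $v$ is bounded in $\C^{1/2}_\sigma$ on bounded time intervals and solves \eqref{mild}. By uniqueness, $X$ is the solution started from $X_0$, which proves (c). Finally, (c) implies (a).
\end{proof}

In the last theorem $\dist$ is the Prokhorov distance between probability measures on $U$.

\begin{theorem}\label{attract}
The set $\G$ is non-empty and compact, and
$$
\lim_{T\to\infty}\ \sup_\nu\ \frac1T\int_0^T\dist(\nu\mathcal P_t,\G)\,dt=0,
$$
where the supremum runs over all probability measures on $U$. In particular, for every $u\in U$ we have $\dist(\delta_u\mathcal P_t,\G)\to0$ as $t\to\infty$ outside a set of density zero. If $\nu\mathcal P_\tau=\nu$ for some $\tau>0$, then $\nu\in\G$.
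\end{theorem}

\begin{proof}
By Theorem \ref{main}, $\G\subset\mathcal K$. By Lemma \ref{ibp}, $\G$ is the common zero set in $\mathcal K$ of the continuous functions $\J(\cdot\,;F,f)$, so it is compact.

Let $\mathcal K'$ be a compact subset of $\mathcal K\setminus\G$. There are finitely many pairs $(F_i,f_i)$ such that $\sum_i|\J(\cdot\,;F_i,f_i)|^2\ge1$ on $\mathcal K'$. By Theorem \ref{rate}, the proportion of times $t\le T$ with $\nu_t\in\mathcal K'$ is $O(1/\log T)$, uniformly in $\nu$. Since $\nu_t\in\mathcal K$ for all $t\ge1$, this shows that $\G$ is not empty. The choice $\mathcal K'=\{\lambda\in\mathcal K:\dist(\lambda,\G)\ge\varepsilon\}$ gives the limit.

If $\nu_\tau=\nu$, then $\dist(\nu_t,\G)$ is periodic with mean zero, so $\nu_t\in\G$ for some $t<\tau$. This measure is invariant, and hence $\nu=\nu_\tau=\nu_t$.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

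We prove Proposition \ref{sol}. The energy estimates follow \cite{MW17} and \cite{TW18}, and the time-dependent weight is that of \cite{HL15}. Constants may now depend on $T$. By \eqref{binom}, equation \eqref{mild} has the form
\begin{equation}\label{veq}
\partial_tv+Av=-a_0v^n+\sum_{k=0}^{n-1}y_kv^k ,
\end{equation}
where $a_0>0$ and the $y_k$ are linear combinations of $1,Y^{:1:},\dots,Y^{:n:}$. For positive times, $\phi-Z^L$ solves the same equation with $Y$ replaced by $Z^L$. Put $q=130n$ and $\delta=1/(nq)$.

\medskip
\emph{A priori bound.} Let $v$ be a spatially periodic solution of \eqref{veq} on $[0,T]$, and let $x\in\Z^2$. We claim that
\begin{equation}\label{apriori}
|v_t|_{3/4,x}\lesssim\mathcal Y_x:=1+\sum_{k,z}e^{-|z-x|}\int_0^T|y_k(s)|_{-\delta,z}^q\,ds,
\end{equation}
with a constant independent of the period and of $v_0$. The claim is for $t=T$ in general, and for all $t\le T$ if $v_0=0$.

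Let $2\le p\le64n$ be even, and put $r=p+n-1$, $\omega=e^{-\jb{\cdot-x}}$ and
$$M_z=1+\int_{z+B_1}\big(v^{p-2}|\nabla v|^2+v^r\big).$$
Sobolev's inequality for $v^{p/2}$ gives $\int_{z+B_1}|v|^s\lesssim M_z^{s/p}$ for every $s\ge0$. For $k<n$, the function $g=\eta_z\,\omega\,v^{p-1+k}/\omega(z)$ therefore satisfies $\|g\|_{W^{1,1}}\lesssim M_z^n$, while H\"older's inequality gives $\|g\|_{L^1}\lesssim M_z^{1-1/r}$. As $2r\le q$, interpolation yields $\|g\|_{B^\delta_{1,1}}\lesssim M_z^{1-1/q}$. By duality and Young's inequality,
$$
|(y_k,\omega v^{p-1+k})|\le\sum_z\omega(z)\big(\varepsilon M_z+C_\varepsilon|y_k|_{-\delta,z}^q\big).
$$
We test \eqref{veq} with $\omega v^{p-1}$ and use $|\Delta\omega|\lesssim\omega$. This gives
$$
\frac d{dt}\int\omega v^p+c\int\omega\big(v^{p-2}|\nabla v|^2+v^r\big)\lesssim1+\sum_{k,z}\omega(z)|y_k|_{-\delta,z}^q .
$$
If $v_0=0$, integrate this and put $J=[0,T]$. In general, first multiply by $t^r$, use $rt^{r-1}v^p\le\frac c2t^rv^r+C$, and put $J=[T/2,T]$.

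Let $1\le k\le n$ and $|z-x|\le2$. The cases $p=2k$ and $p=64k$ bound $\eta_zv^k$ by $C\mathcal Y_x^{1/2}$ in $L^2(J;H^1)\cap L^\infty(J;L^{64})$. By interpolation the same bound holds in $L^{128}(J;H^{1/64,32})$, where $H^{s,p}$ is the Bessel potential space. Since $\delta<1/64$, it follows that $(\partial_t+A)(\eta_xv)$ is bounded by $C\mathcal Y_x$ in $L^{32}(J;H^{-1,32})$. The norm of $e^{-tA}$ from $H^{-1,32}$ to $\C^{3/4}$ is $O(t^{-29/32})$, which belongs to $L^{32/31}(0,T)$. Duhamel's formula, with a cutoff in time when $v_0\ne0$, now gives \eqref{apriori}.

\medskip
\emph{Stability.} Put $\|y\|=\sum_k\sup_{t\le T}t^{1/(2q)}\|y_k(t)\|_{\C^{-\delta}_{\sigma/q}}$. Let $v$ and $\bar v$ be bounded in $\C^{1/2}_\sigma$ and solve \eqref{veq} with coefficients $y$ and $\bar y$ and zero initial values. Since $n\sigma=1/4$, their difference satisfies
$$(\partial_t+A)(v-\bar v)=G\,(v-\bar v)+e,$$
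where $t^{1/(2q)}G_t$ and $t^{1/(2q)}e_t$ have norms at most $K$ and $K\|y-\bar y\|$ in $\C^{-\delta}_{1/4}$. Here $K$ depends only on the norms of $v,\bar v,y,\bar y$. Let
$$b(t)=\sup_ze^{-(1+t)\jb z}|v_t-\bar v_t|_{1/2,z}.$$
The smoothing estimates for the heat semigroup hold with exponential weights, and $\jb z^{1/4}e^{-(t-s)\jb z}\lesssim(t-s)^{-1/4}$. Hence
$$
b(t)\lesssim K\int_0^t(t-s)^{-3/4}s^{-1/(2q)}\big(b(s)+\|y-\bar y\|\big)\,ds .
$$
The singular Gronwall inequality gives
\begin{equation}\label{stab}
\sup_{t\le T}b(t)\le C_K\|y-\bar y\|.
\end{equation}

\emph{Proof of (i)--(iii).} We have $\|e^{-tA}g\|_{\C^{2\kappa}_\kappa}\lesssim t^{-3\kappa/2}\|g\|_U$. By \eqref{binom} and the choice of $\kappa$, the coefficients $y$ depend continuously, in the norm $\|y\|$, on $u\in U$ and on the Wick powers of $Z^L$ in $C([0,T];\C^{-\kappa}_\kappa)$. By \eqref{chaos}, these Wick powers converge in probability as $L\to\infty$.

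Uniqueness follows from \eqref{stab}. For $L<\infty$ a local solution exists by contraction. It is global by \eqref{apriori}, and it satisfies $\sup_{t\le T}\|v_t\|_{\C^{3/4}_\sigma}\lesssim1+\|y\|^q$. For $L=\infty$, approximate $u$ by periodic data. By the last bound and \eqref{stab}, the periodic solutions converge locally in $\C^{1/2}$, uniformly on $[0,T]$, and the limit solves \eqref{mild} and obeys the same bound. The same argument gives local convergence in (iii).

Now apply \eqref{apriori} to $\tilde v=\phi-Z^L$ on $[t-\frac12\min(t,1),t]$, and use Fatou's lemma when $L=\infty$. By \eqref{chaos} and stationarity, all moments of $|\tilde v_t|_{3/4,z}$ are bounded uniformly in $z$, $L$ and $u$ for each $t>0$, and the bounds are uniform in $t\ge1$. In particular $\phi_t\in U$ almost surely, and the Markov property follows from uniqueness. Moreover
$$
\phi_N^{:k:}=\sum_i\binom ki(Z^L)_N^{:i:}(\Theta_N\tilde v)^{k-i},\qquad|\Theta_N\tilde v-\tilde v|_{1/2,z}\lesssim N^{-1/4}\sum_y\jb{y-z}^{-3}|\tilde v|_{3/4,y}.
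$$
Together with \eqref{chaos} this proves (ii). The tightness given by (ii) turns the local convergence in (iii) into convergence in $U$.

\medskip
\emph{Proof of (iv).} The process $v^N=\phi^N-Y$ starts from zero and solves
$$
\partial_tv^N+Av^N=\Theta_N\Big(-a_0(\Theta_Nv^N)^n+\sum_{k<n}y_k^N(\Theta_Nv^N)^k\Big),
$$
where $y^N$ is built from the $Y_N^{:k:}$. By \eqref{chaos}, $\|y^N-y\|\to0$ in probability. The operators $\Theta_N$ are uniformly bounded on each $\C^\alpha$, and they converge in norm to the embedding $\C^\alpha\to\C^{\alpha-1/4}$. The periodic solution $v$ is bounded in $\C^{3/4}$. Gronwall's inequality, applied up to the first time at which $\|v^N-v\|_{\C^{1/2}}=1$, shows that $v^N\to v$ in $C([0,T];\C^{1/2})$ in probability. The binomial formula then gives (iv). \hfill$\Box$

\begin{thebibliography}{99}
\small
\bibitem{AKR97} S. Albeverio, Yu. G. Kondratiev, M. R\"ockner, Ergodicity for the stochastic dynamics of quasi-invariant measures with applications to Gibbs states, J. Funct. Anal. 149 (1997).
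\bibitem{AR91} S. Albeverio, M. R\"ockner, Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Related Fields 89 (1991).
\bibitem{AGS08} L. Ambrosio, N. Gigli, G. Savar\'e, Gradient Flows in Metric Spaces and in the Space of Probability Measures, 2nd ed., Birkh\"auser, 2008.
\bibitem{BE85} D. Bakry, M. \'Emery, Diffusions hypercontractives, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985.
\bibitem{BDW25} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv preprint, 2025.
\bibitem{BDV26} D. A. Bignamini, F. C. De Vecchi, C. Villanueva Mariz, Integration by parts and DLR equations for SPDEs on the whole line, arXiv:2611.14199.
\bibitem{BRW04} V. I. Bogachev, M. R\"ockner, F.-Y. Wang, Invariance implies Gibbsian: some new results, Comm. Math. Phys. 248 (2004).
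\bibitem{DD03} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. 31 (2003).
\bibitem{DHYZ25} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv preprint, 2025.
\bibitem{Fri82} J. Fritz, Stationary measures of stochastic gradient systems, infinite lattice models, Z. Wahrsch. Verw. Gebiete 59 (1982).
\bibitem{GS01} Th. Gallay, S. Slijep\v cevi\'c, Energy flow in formally gradient partial differential equations on unbounded domains, J. Dynam. Differential Equations 13 (2001).
\bibitem{GJS75} J. Glimm, A. Jaffe, T. Spencer, Phase transitions for $\varphi^4_2$ quantum fields, Comm. Math. Phys. 45 (1975).
\bibitem{GRS75} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, Ann. of Math. 101 (1975).
\bibitem{HL15} M. Hairer, C. Labb\'e, A simple construction of the continuum parabolic Anderson model on $\R^2$, Electron. Commun. Probab. 20 (2015).
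\bibitem{HM18} M. Hairer, J. Mattingly, The strong Feller property for singular stochastic PDEs, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{HS77} R. Holley, D. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, Comm. Math. Phys. 55 (1977).
\bibitem{HS81} R. Holley, D. Stroock, Diffusions on an infinite dimensional torus, J. Funct. Anal. 42 (1981).
\bibitem{MW17} J.-C. Mourrat, H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, Ann. Probab. 45 (2017).
\bibitem{PW81} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24 (1981).
\bibitem{RZZ17a} M. R\"ockner, R. Zhu, X. Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, J. Funct. Anal. 272 (2017).
\bibitem{RZZ17b} M. R\"ockner, R. Zhu, X. Zhu, Ergodicity for the stochastic quantization problems on the 2D-torus, Comm. Math. Phys. 352 (2017).
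\bibitem{Sim74} B. Simon, The $P(\phi)_2$ Euclidean (Quantum) Field Theory, Princeton University Press, 1974.
\bibitem{TW18} P. Tsatsoulis, H. Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{ZZ17} R. Zhu, X. Zhu, Strong-Feller property for Navier-Stokes equations driven by space-time white noise, arXiv:1709.09306.
\end{thebibliography}

\end{document}
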